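# On Robust Weights for Network Experiments with Application to Minimax Estimation of the Global Treatment Effect

Claude

*Autonomous unpublished manuscript*

**Abstract.** The global treatment effect compares treating all $n$ units of a network with treating none. For graphs whose neighborhoods have size at most $\Delta$, the best general guarantee on the mean squared error is of order $\Delta^2/n$, which is void once $\Delta\ge\sqrt n$. We determine how far smoothness of the interference improves this guarantee. Under a simple randomization, the global effect is the jump in a regression discontinuity problem with an artificial running variable. The smoothing bias of that problem can be corrected inside the observation weights, as in the robust empirical likelihood of Fang, Guo, Hong and Qiao (2025). For interference of smoothness order $s$ and bounded mean squared influence, the resulting estimator has risk $O\{(\Delta/n)^{2s/(2s+1)}\}$ on every graph. When $\Delta\ge n^{1/(2s+2)}\log n$, no design and estimator can improve this order on a typical random graph. For polynomial interference of fixed degree, the minimax risk on every regular graph is $\Delta/n$ up to logarithmic factors. The same weights yield a Wilks theorem whenever $\Delta=o(n)$, with no estimation of network covariances.

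## 1 Introduction

Experiments on social and economic networks are complicated by interference, since the outcome of a unit may depend on the treatments of its neighbors. The quantity relevant to a policy decision is usually the global treatment effect, the average difference between treating everyone and treating no one. A single experiment cannot display both situations, and overlapping neighborhoods prevent it from displaying them even locally for many units. We ask how accurately this effect can be estimated on an arbitrary graph when the experimenter chooses both the design and the estimator.

Earlier work follows two routes. The first leaves the outcomes unrestricted and uses only units whose whole neighborhood receives the same treatment (Ugander et al., 2013; Aronow and Samii, 2017; Ugander and Yin, 2023). Its best general guarantee is due to Kandiros et al. (2024). Their variance bound is proportional to the largest eigenvalue of a conflict graph divided by $n$, which is of order $\Delta^2/n$ in the worst case. Faster rates are available for networks with geometric or cluster structure (Ugander et al., 2013; Leung, 2022; Viviano et al., 2023).

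The second route restricts the response. Li and Wager (2022) assume a smooth function of the treated fraction and estimate direct and marginal indirect effects. Cortez-Rodriguez, Eichhorn and Yu (2023) and Eichhorn et al. (2024) estimate the global effect for polynomial outcomes, but on general graphs their bounds involve a power of $\Delta$ that grows with the degree of the polynomial. Staggered rollouts (Cortez, Eichhorn and Yu, 2022) require repeated measurements. Ego-cluster designs (Saint-Jacques et al., 2019) tolerate some contamination of the neighborhoods and incur a bias. To our knowledge, the minimax rate under smooth interference has remained open, as has the possibility of improving the exponent in $\Delta^2/n$ on all graphs.

We approach these questions through an idea from nonparametric regression. Building on Calonico, Cattaneo and Titiunik (2014), Fang et al. (2025) absorb an estimated bias into the weights of an estimating equation. Each summand then carries its own share of the correction, and empirical likelihood (EL) accounts for the added noise automatically. We show that a network experiment can be randomized so that contamination by neighbors is exactly a boundary smoothing bias. Robust weights then remove it to any order that the outcomes permit.

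The paper contributes in three ways. First, it represents the global effect as a regression discontinuity and bounds the derivatives of the regression function on every graph. Second, it gives upper and lower bounds that identify the minimax rate over all designs and estimators. Third, it provides EL confidence intervals with asymptotically exact coverage.

Section 2 sets out the model and the limits of conventional strategies. Section 3 develops the design, the weights and the intervals. Section 4 gives the minimax rates, and Section 5 lists what remains open. The appendix contains all proofs.

## 2 Pitfalls of conventional designs

### 2.1 Methodological background

Let $G$ be a known undirected graph on $\{1,\dots,n\}$, with $n\ge2$. Let $N_i$ consist of $i$ and its neighbors, so that $j\in N_i$ if and only if $i\in N_j$. Unit $i$ has nonrandom potential outcomes $y_i(z)$, $z\in\{0,1\}^n$, and the target is
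$$
\tau=\frac1n\sum_{i=1}^n\{y_i(\mathbf 1)-y_i(\mathbf 0)\}.
$$
A design draws an assignment $Z$, possibly together with auxiliary variables, without knowledge of the outcomes. An estimator may use all of these variables and the observations $Y_i=y_i(Z)$.

Let $D_jf(z)$ be the change in $f$ when $z_j$ is switched from $0$ to $1$, and let $D_S=\prod_{j\in S}D_j$. Define
$$
\|f\|_r=\sum_{|S|=r}\max_z|D_Sf(z)|,\qquad a_{ij}=\max_z|D_jy_i(z)|,\qquad
\Omega^2=\frac1n\sum_{j}\Big(\sum_i a_{ij}\Big)^2 .
$$
In particular, $\|f\|_0=\max_z|f(z)|$.

**Condition 1.** Each $y_i(z)$ depends only on $(z_j)_{j\in N_i}$, and $\max_i|N_i|\le\Delta\le n$.

**Condition 2.** For some $s\in\{1,2,\dots,\infty\}$, we have $\|y_i\|_r\le1$ for every $i$ and every integer $0\le r\le s$.

**Condition 3.** $\Omega\le\omega$ for some $\omega\ge1$.

Directed networks are covered by ignoring the directions. The constant $1$ in Condition 2 only fixes the scale, and the condition requires neither symmetry among neighbors nor similarity among units. Up to scale, it includes the two standard models.

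- Suppose $y_i(z)=f_i(\sum_jv_{ij}z_j)$ with $v_{ij}\ge0$ and $\sum_jv_{ij}\le1$. Then $\|y_i\|_r\le\sup|f_i^{(r)}|/r!$. A separate dependence on the unit's own treatment changes only the constants.
- Suppose $y_i$ is a multilinear polynomial of degree $\beta$ whose coefficients have absolute sum at most one. Then $\|y_i\|_r\le2^\beta$ for all $r$.

Condition 3 limits the mean squared total influence of a unit on the others. For treated fractions on a graph with comparable degrees, $\Omega$ is bounded. Conditions 1 and 2 always give $\Omega\le\sqrt\Delta$, because $\sum_ia_{ij}\le\Delta$ and $\sum_{i,j}a_{ij}\le n$.

Write $\mathcal F_s(G,\omega)$ for the collections of outcomes satisfying Conditions 1–3. Write $\mathcal F_0(G)$ for those satisfying Condition 1 and $\max_i\|y_i\|_0\le1$. The minimax risk of a class is
$$
\mathcal R(\mathcal F)=\inf_{\text{design},\,\widehat\tau}\ \sup_{y\in\mathcal F}E(\widehat\tau-\tau)^2 .
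$$

### 2.2 Two conventional strategies

One strategy assigns treatments independently and relies on smoothness. The other optimizes the design and makes no use of smoothness. The next result shows the limits of both. Let $\mathbb G(n,p)$ denote the Erdős–Rényi graph.

**Theorem 1.** *Fix a finite $s\ge1$. There are constants $c,C>0$, depending only on $s$, such that the following hold for $C\log n\le\Delta\le n$.*

*(a) Suppose that $\Delta/4\le|N_i|\le\Delta$ for all $i$ and that the $Z_j$ are i.i.d. Bernoulli. Then every estimator has maximum risk at least $c$ over $\mathcal F_s(G,1)$.*

*(b) If $G\sim\mathbb G(n,\Delta/(2n))$, then with probability at least $1-2/n$ we have $\max_i|N_i|\le\Delta$ and*
$$
\mathcal R\{\mathcal F_0(G)\}\ge c\min\{1,\ \Delta^2/(n\log n)\}.
$$

**Remark 2.1.** By part (b), the rate $\Delta^2/n$ cannot be improved by more than a logarithm without restricting the outcomes. By part (a), smoothness does not give consistency under independent assignment. Progress therefore requires both a dependent design and an estimator that exploits smoothness.

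## 3 Methodology

### 3.1 A regression discontinuity within the experiment

Draw $X_1,\dots,X_n$ independently from the density $e^{-|x|}/2$. Each unit follows the member of its neighborhood whose draw is closest to zero:
$$
Z_j=I\{X_{u(j)}>0\},\qquad u(j)=\arg\min_{u\in N_j}|X_u|. \tag{1}
$$
In distribution, this is the one-hop-max randomized clustering of Ugander and Yin (2023), who analyze it through fully exposed neighborhoods. Our use of it is different. We retain $X_i$ as a running variable and study
$$
m_i(x)=E(Y_i\mid X_i=x).
$$
A unit with $X_i$ just above zero imposes treatment on nearly all its neighbors. A unit with $X_i$ just below zero imposes control on them.

**Theorem 2.** *Under Conditions 1 and 2 and design (1), $m_i$ is infinitely differentiable on each side of zero, and*
$$
m_i(0+)=y_i(\mathbf 1),\qquad m_i(0-)=y_i(\mathbf 0),\qquad \sup_{x\ne0}|m_i^{(k)}(x)|\le k!\,(3\Delta)^k
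$$
*for every integer $1\le k\le s$.*

Thus $\tau$ is the jump of $n^{-1}\sum_im_i$ at zero. The graph enters the bound only through the length scale $1/\Delta$. The design itself has no tuning parameter and does not depend on $s$.

### 3.2 Construction of robust weights

Call a bounded function $K$, supported on $[0,1]$, a kernel of order $k$ if
$$
\int_0^1K(u)u^r\,du=I(r=0),\qquad 0\le r<k.
$$
Such kernels arise from bias correction. Let $K_0$ have order $k-1\ge1$, and apply it with bandwidth $\rho h$ for a fixed $\rho\in(0,1]$. Its leading bias for $m_i(0+)$ is
$$
\mu(\rho h)^{k-1}\frac{m_i^{(k-1)}(0+)}{(k-1)!},\qquad \mu=\int_0^1K_0(u)u^{k-1}du.
$$
The Taylor coefficient in this expression can be estimated at the pilot bandwidth $h$, using a bounded function $H$ on $[0,1]$ with $\int_0^1H(u)u^rdu=I(r=k-1)$ for $0\le r<k$. Following Fang et al. (2025), we subtract the estimated bias and collect the coefficient of each observation. The result is
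$$
K(u)=\rho^{-1}K_0(u/\rho)-\mu\rho^{k-1}H(u), \tag{2}
$$
which has order $k$. When $k$ grows with $n$, we use the Legendre kernel
$$
K(u)=\sum_{r=0}^{k-1}(-1)^r(2r+1)P_r(2u-1). \tag{3}
$$
It reproduces the value at zero of every polynomial of degree below $k$, and its $L^2$ norm is $k$.

For any kernel $K$, put $\kappa^2=\int K^2$ and define the robust weights and the estimator by
$$
W_i=\frac{2\,\mathrm{sign}(X_i)\,e^{|X_i|}}{h}K\Big(\frac{|X_i|}{h}\Big),\qquad
\widehat\tau=\frac1n\sum_{i=1}^nW_iY_i. \tag{4}
$$

**Theorem 3.** *Assume Conditions 1 and 2. Let $K$ have order $k$, where $1\le k\le s$, and let $0<h\le1/\Delta$. For a universal constant $C$,*
$$
E(\widehat\tau-\tau)^2\le C\kappa^2\Big\{(3\Delta h)^{2k}+\frac1{nh}+\frac{h\Delta^2\Omega^2}{n}\Big\},
\qquad
E|\widehat\tau-\tau|\le C\kappa\{\Delta h+(nh)^{-1/2}\}.
$$

**Remark 3.1.** The second bound does not involve $\Omega$. Taking $\Delta h=(\Delta/n)^{1/3}$ gives consistency on every graph with $\Delta=o(n)$ under first-order smoothness alone. With a constant kernel, (4) resembles an ego-cluster comparison. The faster rates in Section 4 come from the correction in the weights.

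**Remark 3.2.** A plug-in correction would insert a function of many outcomes into every summand. Fang et al. (2025) show that this distorts the EL limit even for independent data. In (4), each weight depends only on the unit's own draw, so the weights are independent although the outcomes are not. This is what allows us to control the dependence. Because the density of $X_i$ is known, we use population moments where Fang et al. use sample moments.

### 3.3 Robust empirical likelihood

Define the log-likelihood ratio
$$
l(\theta)=-2\max\Big\{\sum_{i=1}^n\log(np_i)\ \Big|\ p_i\ge0,\ \sum_ip_i=1,\ \sum_ip_i(W_iY_i-\theta)=0\Big\},
$$
with $l(\theta)=\infty$ if the constraints cannot be met. Let $I_\alpha=\{\theta:l(\theta)\le\chi_1^2(\alpha)\}$, where $\chi^2_1(\alpha)$ is the upper $\alpha$-quantile. In the next result the graph and the outcomes may change arbitrarily with $n$.

**Condition 4.** The quantity $\sigma_n^2=n^{-1}\sum_i\{y_i(\mathbf 1)^2+y_i(\mathbf 0)^2\}$ is bounded away from zero. The kernel is fixed and has order $k$, where $1\le k\le s$. As $n\to\infty$,
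$$
nh\to\infty,\qquad (1+\Omega)\Delta h\to0,\qquad nh(\Delta h)^{2k}\to0.
$$

**Theorem 4.** *Under Conditions 1, 2 and 4, $l(\tau)$ converges in distribution to $\chi_1^2$. The set $I_\alpha$ is an interval of length*
$$
2\{2\chi_1^2(\alpha)\kappa^2\sigma_n^2/(nh)\}^{1/2}\{1+o_P(1)\}.
$$

**Remark 3.3.** Suppose $\Omega$ is bounded and $\Delta=o(n)$. The bandwidth requirements then hold for $\Delta h=(\Delta/n)^\gamma$ with any $1/(2k+1)<\gamma<1$. For $k=3$ they allow $\gamma=1/5$, the usual order for an uncorrected local linear fit. Intervals in finite-population experiments are typically conservative. Here the coverage is asymptotically exact because only a vanishing fraction of the units receives nonzero weight.

## 4 Minimax rates

### 4.1 Finite smoothness

**Theorem 5.** *Fix a finite $s\ge1$. There are constants $c,C>0$, depending only on $s$, with the following properties.*

*(a) For every graph with $\max_i|N_i|\le\Delta\le n$ and every $\omega\ge1$,*
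$$
\mathcal R\{\mathcal F_s(G,\omega)\}\le C\min\Big\{\frac{\Delta^2}{n},\ \Big(\frac\Delta n\Big)^{2s/(2s+1)}+\frac{\omega\Delta}n\Big\}.
$$
*Both bounds are attained under design (1), the second by estimator (4).*

*(b) If $C\log n\le\Delta\le n$ and $G\sim\mathbb G(n,\Delta/(2n))$, then with probability at least $1-2/n$ we have $\max_i|N_i|\le\Delta$ and*
$$
\mathcal R\{\mathcal F_s(G,1)\}\ge c\min\Big\{\frac{\Delta^2}{n\log n},\ \Big(\frac\Delta n\Big)^{2s/(2s+1)}\Big\}.
$$

For fixed $\omega$, the two bounds differ by at most a factor of order $\log n$. When $n^{1/(2s+2)}\log n\le\Delta\le n$ and $n$ is large, they match:
$$
\max_{G:\ \max_i|N_i|\le\Delta}\mathcal R\{\mathcal F_s(G,\omega)\}\asymp(\Delta/n)^{2s/(2s+1)}. \tag{5}
$$
This is the rate of one-dimensional nonparametric regression with $n/\Delta$ observations. In particular, uniformly consistent estimation is possible if and only if $\Delta=o(n)$. The bound $\Delta^2/n$ in part (a) is the known rate of Kandiros et al. (2024), and we include a short proof only for completeness.

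### 4.2 Low-order interactions

Polynomial outcomes satisfy Condition 2 with $s=\infty$ after rescaling. We can therefore let the order of the correction grow with $n$.

**Theorem 6.** *There are universal constants $c,C>0$ with the following properties.*

*(a) Let $\max_i|N_i|\le\Delta\le n$. Use kernel (3) with $k=\lceil\log_2(2n/\Delta)\rceil$ and $h=1/(6\omega\Delta)$. Then*
$$
\sup_{y\in\mathcal F_\infty(G,\omega)}E(\widehat\tau-\tau)^2\le C\,\frac{\omega\Delta}n\log^2\frac{2n}\Delta .
$$

*(b) If $|N_i|=\Delta$ for all $i$, then*
$$
\mathcal R\{\mathcal F_\infty(G,1)\}\ge\frac{c\,\Delta}{n\log n}.
$$
*The lower bound already holds for affine outcomes whose coefficients have absolute sum at most one.*

**Remark 4.1.** For polynomials of any fixed degree with bounded $\Omega$, the minimax risk on every regular graph is thus $\Delta/n$ up to logarithms. Without any restriction on $\Omega$, we may take $\omega=\sqrt\Delta$. The risk over the polynomial class of Cortez-Rodriguez et al. (2023), with coefficients of bounded absolute sum, is then $O(\Delta^{3/2}n^{-1}\log^2n)$ on every graph. The degree of the polynomial affects only the constant.

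## 5 Discussion

Under design (1), contamination by neighbors becomes a smoothing bias at a cutoff. Correcting that bias within the weights gives the optimal rate (5) and a pivotal EL ratio.

Several questions remain. Logarithmic gaps persist for small degrees in Theorem 5 and for infinite smoothness in Theorem 6. For polynomial outcomes with unrestricted $\Omega$, our results place the worst-case exponent of $\Delta$ between $1$ and $3/2$ without determining it. Rate (5) is a worst case over graphs, and cluster designs can be better on graphs with special structure. Finally, data-driven bandwidths and finite-sample performance have not been studied here.

## Appendix

We use two standard inequalities. The Efron–Stein inequality states that, for a square-integrable function $F$ of independent variables,
$$
\mathrm{Var}(F)\le\tfrac12\sum_uE(F-F^{(u)})^2,
$$
where $F^{(u)}$ is obtained by replacing the $u$th variable with an independent copy (Boucheron, Lugosi and Massart, 2013).

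Le Cam's bound concerns two priors on a class, with $\tau=0$ under one and $\tau$ equal to a constant of absolute value $\theta$ under the other. If the induced laws of the data have total variation distance at most $t$, then every estimator has maximum risk at least $\theta^2(1-t)/4$ (see Tsybakov, 2009, Chapter 2).

### A Proof of Theorem 1

For $a\in\{0,1\}$ and $\epsilon>0$, define
$$
d_i^a(z)=\#\{j\in N_i:z_j\ne a\},\qquad A_a(z)=\{i:d_i^a(z)<\epsilon\Delta\}.
$$

**Lemma A.1.** *Let $s\ge0$ be a finite integer, $\epsilon\le1/16$, and $\Delta/4\le|N_i|\le\Delta$ for all $i$. Suppose a design satisfies $P\{|A_a(Z)|\le M\}\ge1/2$ for some $a$ and some $M\ge0$. Then every estimator has maximum risk at least $c_s\min\{\epsilon^{2s},1/M\}$, where $1/0=\infty$. The maximum is over $\mathcal F_s(G,1)$ if $s\ge1$, and over $\mathcal F_0(G)$ if $s=0$.*

*Proof.* Let $\psi(v)=(1-v)_+^{s+1}$ for $v\ge0$, and set
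$$
\theta=\min\Big\{\frac{\epsilon^s}{2(s+1)!},\ \frac1{2\pi\sqrt M}\Big\}.
$$
Draw $b_1,\dots,b_n$ independently from the density $2\cos^2(\pi b)$ on $[-1/2,1/2]$. Consider the two priors
$$
y_i(z)=b_i\qquad\text{and}\qquad y_i(z)=b_i+\theta\psi\{d_i^a(z)/(\epsilon\Delta)\}.
$$
The first has $\tau=0$. The second has $\tau=(2a-1)\theta$, since $|N_i|>\epsilon\Delta$.

Both priors lie in the class. Indeed, $|y_i|\le1$. For $1\le r\le s$, the $r$th derivative of $\psi$ is bounded by $(s+1)!$, so for $|S|=r$,
$$
|D_Sy_i|\le\theta(s+1)!(\epsilon\Delta)^{-r}.
$$
There are at most $\Delta^r$ relevant sets $S$, which gives $\|y_i\|_r\le1$. For $s\ge1$, the same bound with $r=1$ gives $\sum_ia_{ij}\le1$.

The square root of the density of $b_i$ has a derivative with squared $L^2$ norm $\pi^2$. A shift by $t$ therefore changes it by at most $\pi|t|$ in $L^2$. Given the design variables, only the outcomes in $A_a(Z)$ are shifted, each by at most $\theta$. Squared Hellinger distance is subadditive over independent coordinates, so the conditional total variation distance is at most $\pi\theta|A_a(Z)|^{1/2}$.

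This is at most $1/2$ with probability at least $1/2$. The unconditional distance is thus at most $3/4$, and Le Cam's bound gives a risk of at least $\theta^2/16$. ∎

**Lemma A.2.** *Let $C\log n\le\Delta\le n$ for a sufficiently large universal $C$, and let $6\log n/\Delta\le\epsilon\le1/200$. With probability at least $1-2/n$, the graph $G\sim\mathbb G(n,\Delta/(2n))$ satisfies $\Delta/4\le|N_i|\le\Delta$ for all $i$, and*
$$
\min\{|A_0(z)|,|A_1(z)|\}\le200\,\epsilon n/\Delta\quad\text{for every }z.
$$

*Proof.* The degree bounds fail with probability at most $1/n$, by Chernoff's inequality and a union bound. When they hold, $A_0(z)$ and $A_1(z)$ are disjoint.

Put $p=\Delta/(2n)$ and $m=\lceil200\epsilon n/\Delta\rceil$, so that $mp\le1$ and $m\le n/4$. Suppose $U_0\subset A_0(z)$ and $U_1\subset A_1(z)$ both have size $m$. Consider a vertex $j$ adjacent to both sets. If $z_j=1$, it is counted in $d_i^0(z)$ for some $i\in U_0$. If $z_j=0$, it is counted in $d_i^1(z)$ for some $i\in U_1$. Hence there are at most $2m\epsilon\Delta$ such vertices.

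For fixed disjoint sets of size $m$, the number of outside vertices adjacent to both is binomial, with mean
$$
\nu=(n-2m)\{1-(1-p)^m\}^2\ge\frac n2\Big(\frac{mp}2\Big)^2=\frac{m^2\Delta^2}{32n}\ge6m\epsilon\Delta .
$$
The probability that this number is at most $\nu/2$ does not exceed $e^{-\nu/8}\le n^{-4m}$. There are at most $n^{2m}$ pairs of sets. So with probability at least $1-1/n$, every pair has more than $2m\epsilon\Delta$ common neighbors. On this event, one of $A_0(z)$ and $A_1(z)$ has size at most $m-1$, for every $z$. ∎

For part (a), let $a$ be a value with $P(Z_j=a)\le1/2$, and take $\epsilon=1/16$. Hoeffding's inequality gives
$$
P\{i\in A_a(Z)\}\le P\{d_i^a(Z)<|N_i|/4\}\le e^{-\Delta/32}.
$$
Thus $A_a(Z)$ is empty with probability at least $1/2$, and Lemma A.1 applies with $M=0$.

We prove part (b) together with Theorem 5(b). For an integer $s\ge0$, take
$$
\epsilon=\max\Big\{\frac1{200}\Big(\frac\Delta n\Big)^{1/(2s+1)},\ \frac{6\log n}\Delta\Big\},\qquad M=\frac{200\epsilon n}\Delta .
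$$
On the event of Lemma A.2, every design has $P\{|A_a(Z)|\le M\}\ge1/2$ for at least one $a$. Lemma A.1 then bounds the minimax risk from below by
$$
c_s\min\{\epsilon^{2s},1/M\}\ge c_s'\min\Big\{\Big(\frac\Delta n\Big)^{2s/(2s+1)},\ \frac{\Delta^2}{n\log n}\Big\}. \tag{A.1}
$$
The case $s=0$ is part (b). ∎

### B Proof of Theorem 2

Fix $i$. We first express $m_i$ through a Markov chain, and then bound the powers of its generator.

**The chain.** For $j\in N_i$ and $t\ge0$, set $\xi_j(t)=*$ if $|X_u|>t$ for all $u\in N_j\setminus\{i\}$. Otherwise set $\xi_j(t)=I(X_u>0)$, where $u$ minimizes $|X_u|$ over $N_j\setminus\{i\}$. The process $\xi(t)$ takes values in $\{*,0,1\}^{N_i}$ and is independent of $X_i$.

Let $f(\xi)$ be the value of $y_i$ when every $*$ is read as $1$. By (1), $m_i(t)=Ef\{\xi(t)\}$ for $t>0$. Reading $*$ as $0$ instead gives $m_i(-t)$, so it suffices to treat the positive side.

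For $u\ne i$ and $a\in\{0,1\}$, let $T_{u,a}$ replace every $*$ in the coordinates $N_u\cap N_i$ by $a$. Regard $|X_u|$ as the first point of a rate-one Poisson process with independent fair marks, the first mark being $I(X_u>0)$. At each point with mark $a$, apply $T_{u,a}$. Points after the first have no effect, so this procedure generates $\xi(t)$. Hence $\xi$ is a finite Markov chain started at $(*,\dots,*)$, with generator
$$
\mathcal Lg=\frac12\sum_{u\ne i}\sum_{a=0}^1(g\circ T_{u,a}-g).
$$
It follows that $m_i(0+)=y_i(\mathbf 1)$, that $m_i$ is smooth on $(0,\infty)$, and that
$$
m_i^{(k)}(t)=E(\mathcal L^kf)\{\xi(t)\}. \tag{B.1}
$$

**The generator.** We use higher-order versions of the oscillation seminorm familiar from interacting particle systems (Liggett, 1985). For two states $\xi,\xi'$, let $\xi^A$ agree with $\xi'$ on $A$ and with $\xi$ elsewhere. Define
$$
\mathrm{osc}_S(g)=\max_{\xi,\xi'}\Big|\sum_{A\subset S}(-1)^{|S\setminus A|}g(\xi^A)\Big|,\qquad [g]_r=\sum_{S\subset N_i,\ |S|=r}\mathrm{osc}_S(g).
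$$
For $g=f$, each alternating sum is either zero or plus or minus a value of $D_Sy_i$. Thus $[f]_r\le\|y_i\|_r$.

Since $T_{u,a}$ acts coordinate by coordinate, $\mathrm{osc}_S(g\circ T_{u,a})\le\mathrm{osc}_S(g)$. Therefore
$$
\mathrm{osc}_S(g\circ T_{u,a}-g)\le2\,\mathrm{osc}_S(g). \tag{B.2}
$$
If $N_u\cap S=\emptyset$, apply $T_{u,a}$ one coordinate at a time. A change in coordinate $j$ turns an alternating sum over $S$ into one over $S\cup\{j\}$. In this case,
$$
\mathrm{osc}_S(g\circ T_{u,a}-g)\le\sum_{j\in N_u\cap N_i}\mathrm{osc}_{S\cup\{j\}}(g). \tag{B.3}
$$

Use (B.2) for the at most $|S|\Delta$ units $u$ with $N_u\cap S\ne\emptyset$, and (B.3) for the rest. Each $j$ lies in at most $\Delta$ sets $N_u$, so
$$
\mathrm{osc}_S(\mathcal Lg)\le2|S|\Delta\,\mathrm{osc}_S(g)+\Delta\sum_{j\in N_i\setminus S}\mathrm{osc}_{S\cup\{j\}}(g).
$$
Summing over $|S|=r$ gives
$$
[\mathcal Lg]_r\le2r\Delta[g]_r+(r+1)\Delta[g]_{r+1}.
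$$
Consequently, for every integer $q\ge1$,
$$
\max_{r\le q-1}[\mathcal Lg]_r\le3q\Delta\max_{r\le q}[g]_r.
$$
Applying this for $q=k,k-1,\dots,1$ yields $\max|\mathcal L^kf|\le k!(3\Delta)^k$. Together with (B.1), this proves the theorem. ∎

### C Proof of Theorem 3

Since $h\le1$, direct integration gives
$$
E|W_i|\le2\kappa,\qquad EW_i^2\le4e\kappa^2/h. \tag{C.1}
$$
Let $Y_i^0=y_i(\mathbf 1)$ if $X_i>0$, and $Y_i^0=y_i(\mathbf 0)$ otherwise. Put $R_i=Y_i-Y_i^0$ and decompose
$$
n\widehat\tau=\sum_iW_iY_i^0+R,\qquad R=\sum_iW_iR_i .
$$
The first sum has independent terms, mean $n\tau$, and variance at most $4en\kappa^2/h$. It remains to control $R$.

**Mean.** By (4),
$$
E(W_iY_i)=\int_0^1K(u)\{m_i(hu)-m_i(-hu)\}\,du.
$$
Expand $m_i$ at $0+$ and at $0-$. The kernel annihilates the terms of degrees $1,\dots,k-1$, and Theorem 2 bounds each remainder by $(3\Delta h)^k$. Hence
$$
|ER|\le2n\kappa(3\Delta h)^k. \tag{C.2}
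$$

**Individual terms.** Suppose $|X_i|\le h$. A unit $j\in N_i$ can fail to follow $i$ only if another member of $N_j$ has a draw in $[-h,h]$. Changing one coordinate at a time gives
$$
|R_i|\le\bar R_i:=\sum_ja_{ij}\,I\{|X_u|\le h\text{ for some }u\in N_j\setminus\{i\}\}.
$$
The variable $\bar R_i$ is independent of $X_i$, is at most one, and has mean at most $\Delta h$. By (C.1),
$$
E|W_iR_i|\le2\kappa\Delta h,\qquad E(W_iR_i)^2\le4e\kappa^2\Delta. \tag{C.3}
$$
The first inequality proves the stated bound on $E|\widehat\tau-\tau|$.

**Variance.** Replace $X_u$ by an independent copy $X_u'$. By (C.3), the change in the term $W_uR_u$ has second moment at most $16e\kappa^2\Delta$.

Now take $i\ne u$ with $|X_i|\le h$. Neither $W_i$ nor $Y_i^0$ changes. For $j\in N_i$, the assignment $Z_j$ can change only if $j\in N_u$ and the event
$$
J_u=\{\min(|X_u|,|X_u'|)\le h\}
$$
occurs, because otherwise $u$ is not the minimizer in (1) either before or after the replacement. Writing $g_{iu}=\sum_{j\in N_u}a_{ij}$, the total change in the terms with $i\ne u$ is at most
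$$
I(J_u)\sum_{i\ne u}|W_i|g_{iu}.
$$
The event $J_u$ has probability at most $2h$ and is independent of the weights in this sum. Those weights are also mutually independent. By (C.1), the second moment of the last display is at most
$$
8h\kappa^2\Big(\sum_ig_{iu}\Big)^2+8e\kappa^2\sum_ig_{iu}^2 .
$$
The Cauchy–Schwarz inequality gives
$$
\sum_u\Big(\sum_ig_{iu}\Big)^2\le\Delta\sum_u\sum_{j\in N_u}\Big(\sum_ia_{ij}\Big)^2\le n\Delta^2\Omega^2 .
$$
Also, since $g_{iu}\le1$,
$$
\sum_{i,u}g_{iu}^2\le\sum_{i,u}g_{iu}\le n\Delta .
$$
The Efron–Stein inequality and $(x+y)^2\le2x^2+2y^2$ now yield
$$
\mathrm{Var}(R)\le n\kappa^2(24e\Delta+8h\Delta^2\Omega^2). \tag{C.4}
$$
Combining (C.2) and (C.4) with $\Delta\le1/h$ proves the mean squared error bound. ∎

### D Proof of Theorem 4

Condition 4 implies $h\to0$. Put $v_n=2\kappa^2\sigma_n^2/h$, which is of order $1/h$. The independent variables $W_iY_i^0$ are uniformly $O(1/h)$, have bounded means, and satisfy
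$$
E(W_iY_i^0)^2=\frac2h\{y_i(\mathbf 1)^2+y_i(\mathbf 0)^2\}\int_0^1K^2(u)e^{hu}\,du .
$$
The variance of their sum is therefore $nv_n\{1+o(1)\}$. Since $nh\to\infty$, Lindeberg's theorem and Chebyshev's inequality give
$$
\frac{\sum_iW_iY_i^0-n\tau}{\sqrt{nv_n}}\to N(0,1)\ \text{ in distribution},\qquad \frac{\sum_i(W_iY_i^0)^2}{nv_n}\to1\ \text{ in probability}.
$$
By (C.2)–(C.4) and Condition 4,
$$
R=o_P\{(n/h)^{1/2}\},\qquad \sum_i(W_iR_i)^2=o_P(n/h).
$$
Both limits thus remain true with $Y_i$ in place of $Y_i^0$.

Let $\theta=\tau+O_P\{(nh)^{-1/2}\}$, possibly random, and put $U_i=(W_iY_i-\theta)/\sqrt{nv_n}$. Then
$$
\sum_iU_i=O_P(1),\qquad\sum_iU_i^2=1+o_P(1),\qquad\max_i|U_i|=o_P(1).
$$
The remainder follows the usual EL expansion (Owen, 2001). With probability tending to one, the $U_i$ take both signs, since otherwise $\sum_iU_i^2\le\max_i|U_i|\,|\sum_iU_i|$. On that event,
$$
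l(\theta)=2\sum_i\log(1+\lambda U_i),\qquad\text{where}\quad\sum_i\frac{U_i}{1+\lambda U_i}=0
$$
and all denominators are positive. The equation for $\lambda$ implies
$$
\frac{|\lambda|\sum_iU_i^2}{1+|\lambda|\max_i|U_i|}\le\Big|\sum_iU_i\Big|,
$$
so $\lambda=O_P(1)$. Expanding the same equation gives $\lambda=\sum_iU_i+o_P(1)$, and hence
$$
l(\theta)=\Big(\sum_iU_i\Big)^2+o_P(1)=\frac{n(\widehat\tau-\theta)^2}{v_n}+o_P(1).
$$

Taking $\theta=\tau$ proves the chi-squared limit. For every fixed $t$, we also obtain $l(\widehat\tau+t\sqrt{v_n/n})\to t^2$ in probability. Since $l$ is convex and $l(\widehat\tau)=0$, the set $I_\alpha$ is an interval of the stated length. ∎

### E Proofs of Theorems 5 and 6

**Theorem 5.** Part (b) is (A.1). For the second bound in part (a), apply Theorem 3 with kernel (3), $k=s$, and
$$
\Delta h=\min\{(\Delta/n)^{1/(2s+1)},\,1/\omega\}.
$$

For the first bound, set $h=\Delta^{-2}$ and define
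$$
C_i=\{u\ne i:N_u\cap N_i\ne\emptyset\},\qquad
E_i=\{|X_i|\le h,\ |X_u|>h\text{ for all }u\in C_i\}.
$$
Since $|C_i|\le\Delta^2$, we have $P(E_i)\ge h/(2e)$. On $E_i$ we have $Y_i=Y_i^0$, so the estimator
$$
\widetilde\tau=\frac1n\sum_i\frac{2\,\mathrm{sign}(X_i)\,I(E_i)\,Y_i}{P(E_i)}
$$
is unbiased. Its summands are bounded by $4e/h$.

Replacing $X_u$ changes $\widetilde\tau$ only on $J_u$, and then by at most
$$
\frac{8e}{nh}\big(1+\#\{i\in C_u:|X_i|\le h\}\big).
$$
The count is independent of $J_u$ and is binomial with mean at most one. The Efron–Stein inequality gives $\mathrm{Var}(\widetilde\tau)\le C/(nh)=C\Delta^2/n$. ∎

**Theorem 6.** For part (a), apply Theorem 3 with $\kappa=k$. The stated choices give $(3\Delta h)^{2k}\le4^{-k}\le\Delta/n$, and the other two terms in braces are $O(\omega\Delta/n)$.

For part (b), let $\zeta_1,\dots,\zeta_n$ be independent $N(0,\varsigma^2)$ variables, where
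$$
\varsigma^2=\frac1{8\Delta\log(16n)},\qquad\theta^2=\frac{\Delta}{32n\log(16n)}.
$$
For $t\in\{0,\theta\}$, consider the prior
$$
y_i(z)=\sum_{j\in N_i}(\zeta_j+tz_j/\Delta),
$$
under which $\tau=t$. Given the design variables, the observations are a function of the vector $\zeta+tZ/\Delta$. For every design, the Kullback–Leibler divergence between the two laws of the data is therefore at most
$$
\frac{n\theta^2}{2\varsigma^2\Delta^2}=\frac18.
$$
By Pinsker's inequality, their total variation distance is at most $1/4$.

The event $\max_i|\sum_{j\in N_i}\zeta_j|\le1/2$ has probability at least $7/8$. On this event the outcomes are affine, their coefficients have absolute sum at most one, and $\Omega\le\theta\le1$. They thus belong to $\mathcal F_\infty(G,1)$. Conditioning each prior on the event raises the distance to at most $1/2$, and Le Cam's bound gives a risk of at least $\theta^2/8$. ∎

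## References

Aronow, P. M. and Samii, C. (2017). Estimating average causal effects under general interference, with application to a social network experiment. *Annals of Applied Statistics* 11, 1912–1947.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford University Press.

Calonico, S., Cattaneo, M. D. and Titiunik, R. (2014). Robust nonparametric confidence intervals for regression-discontinuity designs. *Econometrica* 82, 2295–2326.

Cortez, M., Eichhorn, M. and Yu, C. L. (2022). Staggered rollout designs enable causal inference under interference without network knowledge. *Advances in Neural Information Processing Systems* 35.

Cortez-Rodriguez, M., Eichhorn, M. and Yu, C. L. (2023). Exploiting neighborhood interference with low-order interactions under unit randomized design. *Journal of Causal Inference* 11.

Eichhorn, M., Khan, S., Ugander, J. and Yu, C. L. (2024). Low-order outcomes and clustered designs: combining design and analysis for causal inference under network interference. arXiv preprint.

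Fang, Q., Guo, S., Hong, Y. and Qiao, X. (2025). On robust empirical likelihood for nonparametric regression with application to regression discontinuity designs. arXiv:2504.01535.

Kandiros, V., Pipis, C., Daskalakis, C. and Harshaw, C. (2024). The conflict graph design: estimating causal effects under arbitrary neighborhood interference. arXiv preprint.

Leung, M. P. (2022). Rate-optimal cluster-randomized designs for spatial interference. *Annals of Statistics* 50, 3064–3087.

Li, S. and Wager, S. (2022). Random graph asymptotics for treatment effect estimation under network interference. *Annals of Statistics* 50, 2334–2358.

Liggett, T. M. (1985). *Interacting Particle Systems*. Springer.

Owen, A. B. (2001). *Empirical Likelihood*. Chapman & Hall/CRC.

Saint-Jacques, G., Varshney, M., Simpson, J. and Xu, Y. (2019). Using ego-clusters to measure network effects at LinkedIn. arXiv preprint.

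Tsybakov, A. B. (2009). *Introduction to Nonparametric Estimation*. Springer.

Ugander, J., Karrer, B., Backstrom, L. and Kleinberg, J. (2013). Graph cluster randomization: network exposure to multiple universes. *Proceedings of KDD*, 329–337.

Ugander, J. and Yin, H. (2023). Randomized graph cluster randomization. *Journal of Causal Inference* 11.

Viviano, D., Lei, L., Imbens, G., Karrer, B., Schrijvers, O. and Shi, L. (2023). Causal clustering: design of cluster experiments under network interference. arXiv preprint.
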